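\documentclass[10pt]{article}
\usepackage[a4paper,margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\HH}{\mathcal H}
\newcommand{\Dir}{\mathscr D}
\newcommand{\cE}{\mathsf E}
\newcommand{\dd}{\mathsf d}
\newcommand{\ee}{\mathsf e}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\erf}{erf}
\allowdisplaybreaks

\title{\bfseries Universal Corrections to Diffusion in One-Dimensional Lattice Gases via an Exact Fluctuation-Dissipation Decomposition}
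\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the first correction to diffusion predicted by Michailidis, Abanin and Delacr\'etaz for one-dimensional reversible exclusion processes with positive, finite-range, nearest-neighbour exchange rates. Uniformly in space, the equilibrium density correlation function equals the heat kernel plus a term of relative order $t^{-1/2}$ with an explicit universal profile. Where the derivative of the diffusion coefficient vanishes, we obtain the predicted term of relative order $t^{-1}\log t$. The invariant measure may be any finite-range Gibbs measure, and no gradient condition is assumed. The proof rests on an exact decomposition of the current into a discrete gradient and an element of the range of the generator.
\end{abstract}

\tableofcontents

\section{Introduction}
In \cite{cdh19}, Chen-Lin, Delacr\'etaz and Hartnoll used an effective field theory to compute how thermal fluctuations modify the law of diffusion. The diffusion coefficient $D$ depends on the density, which fluctuates, and so a density wave couples to pairs of other density waves. In \cite{mad24}, Michailidis, Abanin and Delacr\'etaz turned this into a prediction with no free parameter for one-dimensional systems with one conserved quantity. The equilibrium correlation function should differ from the heat kernel by a \textit{one-loop correction} of relative order $t^{-1/2}$. Its profile is universal, and its amplitude involves only $D$, $D'$ and the compressibility. If $D'=0$, as happens under particle-hole symmetry, a \textit{two-loop correction} of relative order $t^{-1}\log t$ should take its place. They tested the theory in simulations of gradient lattice gases and quantum chains; see also \cite{del26}.

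The rigorous results that we know of identify only the leading term. The sharp decay to equilibrium was found in \cite{jlqy99} for zero-range processes. For Kawasaki dynamics with mixing Gibbs measures, \cite{ccr05} gives the exponent up to an arbitrarily small loss. More recently, quantitative homogenisation \cite{ggm22,fgw24} has given the leading term for non-gradient systems with product measures, with an error that is smaller by an unspecified power of $t$; see \cite{gmn24} for the continuum and \cite{gy25} for exclusion processes. For Bernoulli measures, the scaling limits of quadratic fields and of additive functionals of degree two were obtained in \cite{gz26} and \cite{gyz26}.

Here, we prove both predictions, with their exact constants and uniformly in space, for reversible lattice gases with an arbitrary finite-range interaction. This includes the usual Kawasaki dynamics of the Ising chain at every positive temperature. To our knowledge, neither correction had been derived from a microscopic dynamics before.

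The main obstacle is the lack of a gradient condition. The non-gradient method \cite{vy97} writes the current $j$ as a gradient plus a term $Lf$, up to an error that is small but may well exceed the correction we are looking for. We remove this error altogether and prove an identity $j=Lf+H-\tau_1H$, where $f$ and $H$ are convergent series of local functions. The proof is a multi-scale iteration. Each step uses a regularity estimate for harmonic functions on configuration space, which we obtain by the compactness method of Avellaneda and Lin \cite{al87}. Cutoffs by conditional expectations come from \cite{jlqy99}, and the form of our Caccioppoli inequality follows \cite{ggm22}.

The correction is then produced by the nonlinear part of $H$. We replace it by a product of averages over disjoint boxes, as in the second-order Boltzmann-Gibbs principle of \cite{gj14,gjs17}. This requires moving occupation variables under a measure which is not invariant under exchanges. In \cite{grs25}, the increments $\eta_x-\eta_{x+1}$ are reweighted for this purpose, and the resulting error is controlled for weak interactions. We use a weight for which the increment remains an exact gradient, so that there is no error at any temperature. That such gradient rates exist in dimension one is due to Nagahata \cite{nag98}.

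Several questions remain open. Our remainders are of smaller order than the corrections, but we do not reach the sharper remainders predicted in \cite{mad24}, nor the terms of relative order $t^{-1}$. We also do not treat higher dimensions, degenerate rates or several conserved quantities.

\section{Statement of Results}
\subsection{The Fluctuation-Dissipation Decomposition}
The state space is $\{0,1\}^{\mathbb Z}$, and $\eta^{x,y}$ is the configuration $\eta$ with the values at $x$ and $y$ exchanged. For a function $g$ we set
\[
\tau_xg(\eta):=g(\eta_{x+\cdot}),\qquad \dd g:=g-\tau_1g,\qquad \nabla_xg(\eta):=g(\eta^{x,x+1})-g(\eta).
\]

\subsubsection{Assumptions}
\begin{itemize}
\item[] \textbf{Assumption 1 (Invariant Measures).} The Hamiltonian is $\mathscr U=\sum_x\tau_xJ$, where $J$ is a local function. For $\rho\in(0,1)$, $\mu_\rho$ is the Gibbs measure of $\mathscr U-\vartheta\sum_x\eta_x$, with the chemical potential $\vartheta$ chosen so that the density is $\rho$.
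\item[] \textbf{Assumption 2 (Rates).} The generator is $L=\sum_xc_x\nabla_x$, where $c_x=\tau_xc_0$, the function $c_0$ is local and strictly positive, and
\[
c_0(\eta^{0,1})=c_0(\eta)\exp\{\mathscr U(\eta^{0,1})-\mathscr U(\eta)\}.
\]
\end{itemize}
We fix $\rho$ and write $\mu=\mu_\rho$. We denote by $E$ its expectation, by $\|\cdot\|$ the norm of $L^2(\mu)$, and by $\chi:=\sum_x\Cov(\eta_0,\eta_x)$ the compressibility. Constants $c,C>0$ may depend on $\rho$, $J$ and $c_0$. The semigroup $P_t=e^{tL}$ is self-adjoint, with Dirichlet form $\Dir(f,g)=\frac12\sum_xE[c_x\nabla_xf\nabla_xg]$ and $\Dir(f):=\Dir(f,f)$.

Let $\ee:=\eta_0-\eta_1$, and let $j:=c_0\ee$ be the current. For local $F$, put $\Gamma_F:=\sum_x\tau_xF$ and $\ee_F:=\ee+\nabla_0\Gamma_F$. The diffusion coefficient is given by the usual variational formula \cite{spo91,vy97},
\begin{equation}\label{eq:D}
D=D(\rho):=\frac1{2\chi}\inf_{F\text{ local}}E[c_0\ee_F^2].
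\end{equation}
For local $g$, we write $\tilde g(\rho'):=E_{\mu_{\rho'}}[g]$ and $\bar g:=g-\tilde g(\rho)$. Derivatives of $\tilde g$ with no argument are taken at $\rho$. We say that $g$ has \textit{degree at least $n$} if $\tilde g(\rho')=O(|\rho'-\rho|^n)$.

Fix $b\ge2$ such that $J$ depends on at most $b$ consecutive sites and $c_0$ on the sites of $[-b,b]$. Let $\F_r$ denote both the $\sigma$-algebra of the box $\Lambda_r:=[-r,r]$ and the space of real functions measurable with respect to it. Let $\G_r\subset\F_r$ be generated by the number of particles in $I_r:=[-r+b,r-b+1]$ and by the configuration in $\Lambda_r\setminus I_r$. We write
\[
\cE_r:=E[\,\cdot\mid\F_r],\qquad \Pi_r:=E[\,\cdot\mid\G_r].
\]
Radii are rounded down to integers, and are always larger than a suitably large constant $r_0$. Note that $\Pi_rj=0$.

\subsubsection{Main Result}
\begin{theorem}[Fluctuation-Dissipation Decomposition]\label{thm:fd}
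Let Assumptions 1 and 2 hold, and let $\beta:=13/4$.
\begin{enumerate}[i)]
\item There are constants $M\ge3$, $r_0$ and $C$ with the following property. Let $r\ge r_0$, let $w\in\F_r$ satisfy $\Pi_rw=0$, and put $r_i:=M^ir$. Then, in $L^2(\mu)$,
\begin{equation}\label{eq:fd}
w=\sum_{i\ge1}(Lf_i+\dd H_i),
\end{equation}
where $f_i,H_i\in\F_{r_i-2}$ are centred and
\begin{equation}\label{eq:fdbound}
r_i^{-1}\|f_i\|+\|H_i\|+r_i^2\|\dd^2H_i\|\le CM^{-\beta i}r\|w\|.
\end{equation}
\item We have $D>0$. For $w=j$ and $r=r_0$, define $D':=\sum_i\tilde H_i''$ and $D'':=\sum_i\tilde H_i'''$. Then $\sum_i\tilde H_i'=D$ and, as $\delta\to0$,
\begin{equation}\label{eq:taylor}
D(\rho+\delta)=D+D'\delta+\tfrac12D''\delta^2+O(|\delta|^{11/4}).
\end{equation}
\end{enumerate}
\end{theorem}

In particular, $D'$ and $D''$ are the Taylor coefficients of \eqref{eq:D} and do not depend on the decomposition.

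\subsection{Application to the Density Correlation Function}
Our object of interest is the correlation function of the stationary process,
\[
S(x,t):=\Cov(\eta_0,P_t\eta_x).
\]
The two universal profiles are
\begin{align*}
\mathsf F_1(y)&:=\frac{4+y^2}{16\sqrt\pi}\,e^{-y^2/2}+\frac{y(y^2-10)}{32}\,e^{-y^2/4}\erf(y/2),\\
\mathsf F_2(y)&:=\frac{y^4-12y^2+12}{384\sqrt3\,\pi}\,e^{-y^2/4}.
\end{align*}

\begin{theorem}[Corrections to Diffusion]\label{thm:main}
Let Assumptions 1 and 2 hold, let $\rho\in(0,1)$, and write $y=x/\sqrt{Dt}$. As $t\to\infty$, uniformly in $x\in\mathbb Z$:
\begin{enumerate}[i)]
\item we have
\[
S(x,t)=\frac{\chi}{\sqrt{4\pi Dt}}\left\{e^{-y^2/4}+\frac{\chi(D')^2}{D^{5/2}}\,\frac{\mathsf F_1(y)}{\sqrt t}+o\Big(\frac1{\sqrt t}\Big)\right\};
\]
\item if $D'=0$, then
\[
S(x,t)=\frac{\chi}{\sqrt{4\pi Dt}}\left\{e^{-y^2/4}+\frac{\chi^2(D'')^2}{D^3}\,\frac{\log t}{t}\,\mathsf F_2(y)+o\Big(\frac{\log t}t\Big)\right\}.
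\]
\end{enumerate}
\end{theorem}

Item i) is the correction in equations (1)--(2) of \cite{mad24}, and item ii) is the logarithmic term in their equations (4) and (6). Taking $x=0$ gives the following.

\begin{corollary}
The autocorrelation function satisfies
\[
S(0,t)=\frac{\chi}{\sqrt{4\pi Dt}}+\frac{\chi^2(D')^2}{8\pi D^3\,t}+o(t^{-1}).
\]
\end{corollary}

\begin{remark}
If the rates are invariant under $\eta\mapsto1-\eta$, then $D(\rho)=D(1-\rho)$, and item ii) applies at $\rho=\frac12$. An example is the Ising chain with Metropolis rates at zero magnetisation. Neither item requires reflection symmetry.
\end{remark}

\section{Proof of the Fluctuation-Dissipation Decomposition}
\subsection{Properties of the Invariant Measure}\label{sec:static}
The measure $\mu$ is the law of a stationary finite-state Markov chain of order at most $b-1$, and we use its standard properties freely. Changing a bounded number of sites changes probabilities by a bounded factor. Events $A,B$ depending on half-lines at distance $m$ satisfy $|\mu(A\cap B)-\mu(A)\mu(B)|\le Ce^{-cm}\mu(A)\mu(B)$. Weighted sums of translates of local functions obey the joint central limit theorem, with convergence of moments. Finally, $\sum_x\Cov(g,\eta_x)=\chi\tilde g'$.

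We need two published inequalities, whose mixing hypotheses hold for all finite-range interactions in dimension one. The first is the spectral gap of \cite{ly93,cm00}. If $\nu$ is the canonical Gibbs measure on an interval $I$, with any boundary condition and any number of particles, then
\begin{equation}\label{eq:gap}
\Var_\nu(u)\le C|I|^2\sum_{\{x,x+1\}\subset I}E_\nu[(\nabla_xu)^2].
\end{equation}
For the second, let $\partial_xu:=u|_{\eta_x=1}-u|_{\eta_x=0}$. The logarithmic Sobolev inequality of \cite{zeg90,ly93}, together with the Poincar\'e inequality that it implies, states that for local $u$
\begin{equation}\label{eq:lsi}
\Var(u)+\Ent(u^2)\le C\sum_x\|\partial_xu\|^2 .
\end{equation}

The next three lemmas are proved in Appendix \ref{app}.

\begin{lemma}\label{lem:h}
There is a local function $h$, with translates $h_x:=\tau_xh$, such that:
\begin{enumerate}[i)]
\item $j^\circ:=\dd h=c_0^\circ\ee$, where $c_0^\circ\in\F_b$ is nonnegative and satisfies the balance condition of Assumption 2;
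\item $\tilde h'=1$ and $E[j^\circ\ee]=2\chi$;
\item if $x_1<\dots<x_n$ have gaps at least $2b$, then $\prod_i\bar h_{x_i}$ has mean $(\tilde h(\rho')-\tilde h(\rho))^n$ under $\mu_{\rho'}$. Moreover, $\Pi_s\prod_i\bar h_{x_i}$ is the same for all such $n$-tuples in $\Lambda_{s-2b}$.
\end{enumerate}
\end{lemma}

We denote by $L^\circ$ and $\Dir^\circ$ the generator and Dirichlet form of the rates $c^\circ$. Detailed balance gives
\begin{equation}\label{eq:ibp}
E[jg]=-\tfrac12E[j\nabla_0g],\qquad E[j^\circ g]=-\tfrac12E[j^\circ\nabla_0g].
\end{equation}

\begin{lemma}\label{lem:flip}
If $f\in\F_r$, then $\|\partial_xf\|^2\le Cr\Dir(f)$ for all $x$. Consequently, $\Var(f)+\Ent(f^2)\le Cr^2\Dir(f)$.
\end{lemma}

\begin{lemma}\label{lem:ens}
Let $g\in\F_r$ and $|\rho'-\rho|\le1/r$. Then:
\begin{enumerate}[i)]
\item $|\tilde g^{(m)}(\rho')|\le C_mr^{m/2}\|g\|$ for all $m\ge0$;
\item the density of $\mu_{\rho'}$ with respect to $\mu$ on $\F_r$ is $\G_r$-measurable and lies in $[C^{-1},C]$;
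\item if $g$ has degree at least $n$ and $s\ge r$, then $\|\Pi_sg\|\le C_n(r/s)^{n/2}\|g\|$.
\end{enumerate}
\end{lemma}

\subsection{Cutoff Estimates}
By the Markov property, $\cE_r$ commutes with $\nabla_x$ and with multiplication by $c_x$ when $|x|\le r-b$. Also, $\Pi_s\Pi_rg=\Pi_sg$ for $g\in\F_r$ and $s\ge r$. Define
\[
[u]_r^2:=\frac12\sum_{|x|\le r-b}E[c_x(\nabla_x\cE_ru)^2],\qquad |w|_r:=\sup\{E[wu]:[u]_r\le1\},
\]
the latter for $w\in\F_r$ with $\Pi_rw=0$. Jensen's inequality shows that $[u]_r$ is nondecreasing in $r$, so $|w|_r$ is nonincreasing. From \eqref{eq:gap} and the trivial bound $[w]_r\le Cr^{1/2}\|w\|$ we get
\begin{equation}\label{eq:poinc}
\|(\cE_r-\Pi_r)u\|\le Cr[u]_r,\qquad cr^{-1/2}\|w\|\le|w|_r\le Cr\|w\|.
\end{equation}
We call $u$ \textit{harmonic in $\Lambda_R$} if $\Dir(u,f)=0$ for every $f\in\F_{R-2b}$.

\begin{lemma}\label{lem:cut}
The following hold.
\begin{enumerate}[i)]
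\item The function $v:=r^{-1}\sum_{s=r}^{2r-1}\cE_su$ satisfies $\cE_rv=\cE_ru$ and $\Dir(v)\le C([u]_{2r}^2+r^{-2}\|u\|^2)$.
\item If $u$ is harmonic in $\Lambda_{3r}$, then $[u]_r^2\le Cr^{-1}[u]_{3r}\|(\cE_{3r}-\Pi_{3r})u\|$.
\item If $g\in\F_r$ and $s\ge r$, then $\|(1-\cE_s)P_tg\|^2\le Ce^{Ct/r^2-s/r}\|g\|^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $(a_s)_{s\ge r}$ be finitely supported nonnegative weights. Since $\nabla_x\cE_su=0$ for $s\le|x|-2$,
\begin{equation}\label{eq:comm}
\nabla_x\sum_sa_s\cE_su=\sum_{s\ge|x|+b}a_s\cE_s\nabla_xu+\epsilon_x,\qquad \|\epsilon_x\|\le C\Delta_x\max_{|x|-1\le s<|x|+b}a_s,
\end{equation}
where $\Delta_x:=\|(\cE_{|x|+b}-\cE_{|x|-2})u\|$ and $\epsilon_x=0$ for $|x|\le r-b$. Orthogonality of martingale increments gives $\sum_x\Delta_x^2\le C\|u\|^2$. Taking $a_s=1/r$ on $[r,2r)$ proves i).

For ii), we may replace $u$ by $(\cE_{3r}-\Pi_{3r})u$. Insert \eqref{eq:comm} in $\Dir(u,v)=0$. The first term contributes at least $[u]_r^2$, and the errors $\epsilon_x$ contribute at most $Cr^{-1}[u]_{3r}\|u\|$ in absolute value.

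For iii), let $u=P_tg$ and $B:=1+\sum_{m=r}^sa_m(1-\cE_m)$, with $a_m=r^{-1}e^{m/r}$. Put $\alpha_x:=1+\sum_{m<|x|+b}a_m$. Then \eqref{eq:comm} gives $\|\epsilon_x\|\le Cr^{-1}\alpha_x\Delta_x$ and
\[
E[c_x\nabla_xu\,\nabla_xBu]\ge\alpha_xE[c_x(\nabla_xu)^2]-E[c_x\epsilon_x\nabla_xu]\ge-Cr^{-2}\alpha_x\Delta_x^2 .
\]
Expanding $u$ in martingale increments shows that $\sum_x\alpha_x\Delta_x^2\le CE[uBu]$. Hence
\[
\frac d{dt}E[uBu]=-2\Dir(u,Bu)\le Cr^{-2}E[uBu].
\]
Since $Bg=g$ and $E[uBu]\ge ce^{s/r}\|(1-\cE_s)u\|^2$, Gronwall's lemma concludes the proof.
\end{proof}

\subsection{Compactness}
Let $R\to\infty$ along a sequence. For piecewise continuous $\phi$ of compact support, set
\[
Y(\phi):=(\chi R)^{-1/2}\sum_x\phi(x/R)\bar\eta_x,\qquad Y_h(\phi):=(\chi R)^{-1/2}\sum_x\phi(x/R)\bar h_x.
\]
Since $\tilde h'=1$, the pair $(Y,Y_h)$ converges in law to $(\xi,\xi+\xi')$. Here $\xi$ is a standard white noise on $\mathbb R$, and $\xi'$ is a multiple of an independent one.

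A bounded sequence $u=u^R$ in $L^2(\mu)$ \textit{converges weakly} to a square-integrable function $U$ of $\xi$ if $E[ue^{iY(\phi)}]\to E[Ue^{i\xi(\phi)}]$ for all $\phi\in C_c^\infty(\mathbb R)$. It \textit{converges strongly} if, in addition, the norms converge. We use the following facts.
\begin{itemize}
\item Every bounded sequence has a weakly convergent subsequence.
\item If $u\to U$ weakly and $u'\to U'$ strongly, then $E[uu']\to E[UU']$. This follows by approximating $U'$ with trigonometric polynomials.
\item Bounded continuous functions of finitely many variables $Y(\phi)$ converge strongly.
\item If the $\phi_l$ have disjoint supports, then $e^{iY(\phi)}\prod_lY_h(\phi_l)$ converges weakly to $e^{i\xi(\phi)}\prod_l\xi(\phi_l)$.
\end{itemize}
Let $U_n\in L^2(\mathbb R^n)$ be the symmetric kernels of the Wiener chaos expansion of $U$, so that $E[U^2]=\sum_nn!\|U_n\|_2^2$. Then
\begin{align}
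E[Ue^{i\xi(\phi)}]&=e^{-\|\phi\|_2^2/2}\sum_ni^n\langle U_n,\phi^{\otimes n}\rangle,\label{eq:gen}\\
E\big[Ue^{i\xi(\phi)}\big(i\xi(\psi)+\langle\phi,\psi\rangle\big)\big]&=e^{-\|\phi\|_2^2/2}\sum_nni^n\langle U_n,\psi\otimes\phi^{\otimes(n-1)}\rangle.\label{eq:gen2}
\end{align}
In such identities, scaling $\phi$ separates the different $n$, and polarisation then gives access to all product test functions.

\begin{lemma}\label{lem:compact}
Suppose that $\|u\|+R[u]_{3AR}$ is bounded and that $u\to U$ weakly. For $0<\theta\le A$, the sequence $\cE_{\theta R}u$ converges strongly to $E[U\mid\xi|_{[-\theta,\theta]}]$, and
\begin{equation}\label{eq:osc}
\limsup_R\|(\cE_{\theta R}-\Pi_{\theta R})u\|^2\le\sum_{n\ge1}n!\inf_{a\in\mathbb R}\|U_n-a\|^2_{L^2([-\theta,\theta]^n)}.
\end{equation}
\end{lemma}

\begin{proof}
By mixing, $\cE_{\theta R}e^{iY(\phi)}$ converges strongly to the conditional expectation of $e^{i\xi(\phi)}$ given $\xi|_{[-\theta,\theta]}$. Hence $\cE_{\theta R}$ preserves both weak and strong convergence. The bound \eqref{eq:osc} follows from the first assertion, because functions of $Y(\mathbf 1_{[-\theta,\theta]})$ are $\G_{\theta R}$-measurable, and functions of $\xi(\mathbf 1_{[-\theta,\theta]})$ are those whose kernels are constant on the cubes.

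Let $v$ be the cutoff of Lemma \ref{lem:cut} i) with $r=AR$. It suffices to show that, along any subsequence where $v$ has a weak limit $V$, the convergence is strong. We claim that every real trigonometric polynomial $\mathsf P$ in finitely many smooth test functions satisfies
\begin{equation}\label{eq:L1}
\limsup_RE|v-\mathsf P(Y)|\le E|V-\mathsf P(\xi)|.
\end{equation}
This implies that $v\to V$ in law. As $\Dir(v)\le CR^{-2}$, Lemma \ref{lem:flip} makes $v^2$ uniformly integrable, and the norms converge.

To prove \eqref{eq:L1}, put $z:=v-\mathsf P(Y)$. It depends on $O(R)$ sites and satisfies $\Dir(z)\le CR^{-2}$ and $\|\partial_xz\|\le CR^{-1/2}$. Cover its support by $K$ blocks of length $O(R/K)$, separated and flanked by intervals of length $b$. Let $\zeta$ be the configuration in these separators, and $\mathbf N\in\mathbb Z^K$ the vector of particle numbers in the blocks. Given $(\zeta,\mathbf N)$, the blocks are independent, so tensorising \eqref{eq:gap} yields $\|z-E[z\mid\zeta,\mathbf N]\|\le C/K$. Therefore
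\begin{equation}\label{eq:msum}
E|z|\le\frac CK+\sum_{\sigma,\mathbf n}|m_\sigma(\mathbf n)|,\qquad m_\sigma(\mathbf n):=E[z;\ \zeta=\sigma,\ \mathbf N=\mathbf n].
\end{equation}

Fix $K$. Let $\pi_x$ be the ratio of the conditional probabilities of $\eta_x=1$ and $\eta_x=0$ given all other sites. If $x$ lies in the $l$-th block and $\mathbf u_l$ is the $l$-th unit vector, then
\[
E[\eta_xz;\ \zeta=\sigma,\ \mathbf N=\mathbf n+\mathbf u_l]=E[(1-\eta_x)\pi_x(z+\partial_xz);\ \zeta=\sigma,\ \mathbf N=\mathbf n].
\]
We average over $x$ in the block. The averages of $\eta_x$ and of $(1-\eta_x)\pi_x$ both equal $\rho+O(R^{-1/2})$ in $L^2$, whence
\[
\sum_{\mathbf n}|m_\sigma(\mathbf n+\mathbf u_l)-m_\sigma(\mathbf n)|\le C_KR^{-1/2}.
\]
View $R^{K/2}m_\sigma$ as a step function of $(\mathbf n-E\mathbf N)/\sqrt R$. These functions have bounded variation, uniformly in $R$, and they are tight by the Cauchy-Schwarz inequality. Along a subsequence they thus converge in $L^1(\mathbb R^K)$. Up to an arbitrarily small error, the sum in \eqref{eq:msum} is then $\sum_\sigma E[zG_\sigma;\zeta=\sigma]$, where $G_\sigma$ is a fixed smooth, compactly supported function of $(\mathbf N-E\mathbf N)/\sqrt R$ with $|G_\sigma|\le1$.

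We have $\|\partial_x(zG_\sigma)\|\le C'R^{-1/2}$ for all $x$. So, for any fixed $m$, the function $zG_\sigma$ is within $o(1)$ of one that does not depend on the sites at distance at most $m$ from the separators. Letting $m\to\infty$ after $R$, mixing gives $E[zG_\sigma;\zeta=\sigma]=\mu(\zeta=\sigma)E[zG_\sigma]+o(1)$. The function $\sum_\sigma\mu(\zeta=\sigma)G_\sigma$ is bounded by one and converges strongly. Hence the sum in \eqref{eq:msum} is asymptotically at most $E|V-\mathsf P(\xi)|$. Letting $K\to\infty$ proves \eqref{eq:L1}.
\end{proof}

\subsection{Homogenisation}
We call $\omega\in L^2(\mu)$ \textit{closed} if $(\tau_x\omega)_x$ sums to zero along every closed path of exchanges. That is, for any $x_1,\dots,x_m$, with $\eta^0:=\eta$ and $\eta^l:=(\eta^{l-1})^{x_l,x_l+1}$, we require $\sum_l\tau_{x_l}\omega(\eta^{l-1})=0$ almost surely on $\{\eta^m=\eta\}$. Such functions form a closed subspace. It contains $\ee$ and the closure $\mathscr E$ of $\{\nabla_0\Gamma_F:F\text{ local}\}$.

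Let $(\omega,\omega'):=\frac12E[c_0\omega\omega']$, and let $\ee_*$ be the projection of $\ee$ onto $\mathscr E^\perp$ for this inner product. Then $\chi D=(\ee_*,\ee_*)=(\ee,\ee_*)$. Define
\[
\mathfrak m(\omega):=\frac1{2\chi}E[j^\circ\omega].
\]
By \eqref{eq:ibp}, $E[j^\circ\nabla_0\Gamma_F]=-2\sum_xE[\dd h\,\tau_xF]=0$. Hence $\mathfrak m$ vanishes on $\mathscr E$ and $\mathfrak m(\ee_*)=\mathfrak m(\ee)=1$. In particular, $D>0$.

The next lemma is the one-dimensional case of the theorem on closed forms of \cite{vy97}. We include a short proof.

\begin{lemma}\label{lem:closed}
If $\omega$ is closed, then $\omega-\mathfrak m(\omega)\ee_*\in\mathscr E$. In particular, $(\ee_*,\omega)=\chi D\,\mathfrak m(\omega)$.
\end{lemma}

\begin{proof}
It suffices to show that $\omega=0$ if $\omega$ is closed, orthogonal to $\mathscr E$, and $\mathfrak m(\omega)=0$. Integrating $\omega$ along paths in $I_R$ and applying $\cE_R-\Pi_R$, we obtain $u\in\F_R$ with
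\[
\Pi_Ru=0,\qquad \nabla_xu=R^{-3/2}\cE_R\tau_x\omega\quad\text{for }|x|\le R-b.
\]
By \eqref{eq:poinc}, $\|u\|+R[u]_R$ is bounded. Moreover, $u$ is harmonic in $\Lambda_R$, since $\Dir(u,f)=R^{-3/2}(\omega,\nabla_0\Gamma_f)=0$. Let $U$ be a weak limit point, let $\phi,\psi\in C_c^\infty(-\frac13,\frac13)$, and put $\Phi:=e^{iY(\phi)}$. Summation by parts and \eqref{eq:ibp} give
\[
E[u\Phi Y_h(\psi')]=-\frac12\Big(\frac R\chi\Big)^{1/2}\sum_x\psi(x/R)E\big[\tau_xj^\circ\,(\Phi\nabla_xu+u\nabla_x\Phi)\big]+o(1).
\]
The term with $\nabla_xu$ tends to zero by the ergodic theorem, because $E[j^\circ\omega]=0$. In the other term we use
\begin{equation}\label{eq:gradPhi}
\nabla_x\Phi=i\chi^{-1/2}R^{-3/2}\Phi\big(\phi'(x/R)\tau_x\ee+O(R^{-1})\big)
\end{equation}
and $E[j^\circ\ee]=2\chi$, and we find the limit $-i\langle\psi,\phi'\rangle E[Ue^{i\xi(\phi)}]$. By Lemma \ref{lem:compact}, the left-hand side converges to $E[Ue^{i\xi(\phi)}\xi(\psi')]$.

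Comparing with \eqref{eq:gen2}, we see that $\partial_1U_n=0$, so each $U_n$ is constant on $(-\frac13,\frac13)^n$. Now \eqref{eq:osc} and Lemma \ref{lem:cut} ii) give $R^2[u]^2_{R/9}\to0$. On the other hand, $R^2[u]^2_{R/9}\to\frac29(\omega,\omega)$ by the definition of $u$.
\end{proof}

\begin{lemma}\label{lem:hom}
Let $u$ and $U$ be as in Lemma \ref{lem:compact}, let $\phi\in C_c^\infty(-A,A)$ and let $\delta>0$. There are complex $\F_{AR-2b}$-measurable functions $\Phi^\delta$ such that $\|\Phi^\delta-e^{iY(\phi)}\|_\infty\to0$ and, along a subsequence,
\[
\limsup_R\Big|R^2\Dir(u,\Phi^\delta)+De^{-\|\phi\|_2^2/2}\sum_ni^n\langle U_n,\Delta\phi^{\otimes n}\rangle\Big|\le\delta.
\]
\end{lemma}

\begin{proof}
Replacing $u$ by $\cE_{3AR}u$ changes neither term. Let $\Phi:=e^{iY(\phi)}$ and
\[
\omega^R:=R^{1/2}\sum_x\phi'(x/R)\,\tau_{-x}(\Phi\nabla_xu).
\]
This sequence is bounded in $L^2(\mu)$. Let $\omega$ be a limit point in the weak topology of that space. We have
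\[
\tau_y\omega^R=R^{1/2}\sum_x\phi'((x+y)/R)\,\tau_{-x}\Phi\ \nabla_y\tau_{-x}u .
\]
Along a fixed path of exchanges, the coefficient of $\nabla_y\tau_{-x}u$ varies by $O(1/R)$. The sum along a closed path is therefore $O(1/R)$ in $L^2$, and the real and imaginary parts of $\omega$ are closed.

For local $F$, set
\[
\Phi^\delta:=\Phi\exp\Big\{i\chi^{-1/2}R^{-3/2}\sum_x\phi'(x/R)\tau_xF\Big\}.
\]
Then \eqref{eq:gradPhi} holds for $\nabla_x\Phi^\delta$, with $\ee_F$ in place of $\ee$ and with error $O(R^{-1/2})$. Thus
\[
R^2\Dir(u,\Phi^\delta)\to i\chi^{-1/2}(\ee_F,\omega),\qquad R^2\Dir^\circ(u,\Phi)\to i\chi^{1/2}\mathfrak m(\omega).
\]
By Lemma \ref{lem:closed}, the first limit is within $\delta$ of $D$ times the second, if $\ee_F$ is close enough to $\ee_*$. Finally, since $j^\circ=\dd h$, a Taylor expansion gives, in $L^2$,
\[
R^2L^\circ\Phi=\Phi\Big\{iY_h(\phi'')-\frac1{2\chi R}\sum_x\phi'(x/R)^2\tau_x(j^\circ\ee)\Big\}+o(1).
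\]
This converges weakly to $e^{i\xi(\phi)}(i\xi(\phi'')-\|\phi'\|_2^2)$. We conclude by Lemma \ref{lem:compact} and by \eqref{eq:gen2} with $\psi=\phi''$.
\end{proof}

\subsection{Renormalisation Step}
The gain at each scale comes from an estimate for ordinary harmonic functions, which has to be uniform in the dimension.

\begin{lemma}\label{lem:cont}
Let $V$ be a symmetric harmonic function on $Q=(-\frac13,\frac13)^n$ with $\sum_l\partial_lV=0$. For $\theta\le\frac19$,
\[
\inf_a\|V-a\|^2_{L^2([-\theta,\theta]^n)}\le C\theta^9\|V\|^2_{L^2(Q)},
\]
where $C$ does not depend on $n$.
\end{lemma}

\begin{proof}
For $n=1$, $V$ is constant. For $n=2$, it is an even affine function of $x_1-x_2$, and so is again constant.

Let $3\le n\le8$. The homogeneous Taylor polynomials of $V$ at the origin satisfy the same hypotheses. The linear one is a multiple of $\sum_lx_l$, so it vanishes. The quadratic one is $a\sum_lx_l^2+a'(\sum_lx_l)^2$, with $a+a'=0$ and $a+na'=0$, so it vanishes too. Interior estimates give $|V(x)-V(0)|\le C|x|^3\|V\|_{L^2(Q)}$, and hence a bound of order $\theta^{n+6}\le\theta^9$.

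Let $n\ge9$. Since $|x|_\infty$ is $1$-Lipschitz, the classical Caccioppoli inequality between concentric cubes has a constant independent of $n$. Applying it five times bounds the $H^5$ norm of $V$ on $[-\frac19,\frac19]^n$ by $C\|V\|_{L^2(Q)}$. The embedding $H^5\subset L^\infty$ in the first nine variables gives the claim with $a=0$.
\end{proof}

Let $\mathcal A_R$ be the compact, convex and symmetric set of centred $H\in\F_{R-2}$ such that
\[
\Pi_R\dd H=0,\qquad \|H\|+R\|\dd H\|+R^2\|\dd^2H\|\le1 ,
\]
and let $\mathcal N_R(u):=\sup_{H\in\mathcal A_R}E[u\,\dd H]$.

\begin{proposition}\label{prop:step}
There is a constant $C_*$ with the following property. For every $M=3^m$ there is $K$ such that, if $r\ge K$, $R=Mr$ and $u\in\F_R$ is harmonic in $\Lambda_R$, then
\[
[u]_r\le C_*M^{-7/2}[u]_R+K\mathcal N_R(u).
\]
\end{proposition}

\begin{proof}
Fix $M$, and suppose that the inequality fails for every $K$. Normalise the counterexamples so that $\Pi_Ru=0$ and $R[u]_R=1$. Then $R\to\infty$, $\|u\|\le C$ and $R\,\mathcal N_R(u)\to0$. Pass to a subsequence with weak limit $U$.

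Lemma \ref{lem:hom} with $A=\frac13$ shows that each $U_n$ is harmonic in $(-\frac13,\frac13)^n$ in the sense of distributions, and hence smooth there. Next, let $\phi_1,\dots,\phi_n\in C_c^\infty(-\frac13,\frac13)$ have disjoint supports, and put $H:=\prod_lY_h(\phi_l)$. By Lemma \ref{lem:h} iii) and the moment bounds, a fixed positive multiple of $H$ belongs to $\mathcal A_R$ for large $R$. Also, $R\,\dd H$ converges weakly to $\sum_l\xi(\phi_l')\prod_{l'\ne l}\xi(\phi_{l'})$. Lemma \ref{lem:compact} therefore gives
\[
\Big\langle U_n,\sum_l\partial_l(\phi_1\otimes\dots\otimes\phi_n)\Big\rangle=0.
\]
So $\sum_l\partial_lU_n=0$ away from the diagonals, and by continuity in the whole cube.

By \eqref{eq:osc} and Lemma \ref{lem:cont},
\[
\limsup_R\|(\cE_{\theta R}-\Pi_{\theta R})u\|\le C\theta^{9/2}
\]
for $\theta\le\frac19$. After enlarging $C$, this holds for all $\theta\le1$. Put $x_l:=3^{7l/2}\limsup_RR[u]_{3^{-l}R}$. Lemma \ref{lem:cut} ii) gives $x_{l+1}^2\le Cx_l$, and $x_0=1$. Hence $x_m\le C$, with $C$ independent of $m$. This is a contradiction if $C_*>C$.
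\end{proof}

\subsection{Proof of Theorem \ref{thm:fd}}
\begin{proof}[Proof of item i)]
Choose $M$ such that $C_*M^{-7/2}\le M^{-\beta}$, and take $r_0\ge K$. Let $w\in\F_r$ with $\Pi_rw=0$, and put $R=Mr$. For harmonic $u\in\F_R$, Proposition \ref{prop:step} gives
\[
|E[wu]|\le|w|_r\big(M^{-\beta}[u]_R+K\mathcal N_R(u)\big).
\]
By the Hahn-Banach theorem in this finite-dimensional space, there is $H\in K|w|_r\mathcal A_R$ such that $w':=w-\dd H$ satisfies
\[
|E[w'u]|\le M^{-\beta}|w|_r[u]_R\quad\text{for all harmonic }u\in\F_R.
\]
By \eqref{eq:poinc}, $|w'|_R\le C|w|_r$.

Let $f\in\F_{R-2b}$ be the centred solution of $\Dir(f,g)=-E[w'g]$ for all $g\in\F_{R-2b}$. Then $\Dir(f)^{1/2}\le|w'|_R$, so $\|f\|\le CR|w|_r$ by Lemma \ref{lem:flip}. Every $u\in\F_R$ can be written as $u'+g$, with $g\in\F_{R-2b}$, $u'$ harmonic and $[u']_R\le[u]_R$. Since $E[(w'-Lf)u]=E[w'u']$, we obtain
\[
|w-Lf-\dd H|_R\le M^{-\beta}|w|_r .
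\]
We now iterate. The remainders $w_m:=w-\sum_{i\le m}(Lf_i+\dd H_i)$ belong to $\F_{r_m}$, and by \eqref{eq:poinc} they satisfy
\begin{equation}\label{eq:rem}
cr_m^{-1/2}\|w_m\|\le|w_m|_{r_m}\le CM^{-\beta m}r\|w\|.
\end{equation}
This proves \eqref{eq:fd} and \eqref{eq:fdbound}.
\end{proof}

\begin{proof}[Proof of item ii)]
We have already seen that $D>0$. Let $\rho'=\rho+\delta$, and let $m$ be the largest index with $r_m\le1/|\delta|$. In this paragraph, expectations and the inner product $(\cdot,\cdot)$ refer to $\mu_{\rho'}$. Multiply the identity $j=\sum_{i\le m}(Lf_i+\dd H_i)+w_m$ by $\psi:=\sum_{|x|\le s}(x\eta_x+\tau_xF)$, take expectations, and let $s\to\infty$. Away from $\pm s$ we have $\nabla_x\psi=\tau_x\ee_F$. Thus
\[
E[j\psi]\to-(\ee,\ee_F),\qquad E[\psi Lf_i]\to-(\ee_F,\nabla_0\Gamma_{f_i}),\qquad E[\psi\,\dd H_i]\to-\chi(\rho')\tilde H_i'(\rho').
\]
By Lemma \ref{lem:ens} ii), the norms $|w_m|_{r_m}$ at the two densities are comparable. Hence $|E[w_m\psi]|\le Cr_m^{1/2-\beta}(\ee_F,\ee_F)^{1/2}$. Letting $\ee_F$ tend to the minimiser at density $\rho'$, we get
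\[
D(\rho')=\sum_{i\le m}\tilde H_i'(\rho')+O(|\delta|^{\beta-1/2}).
\]
By Lemma \ref{lem:ens} i), $|\tilde H_i^{(l)}|\le Cr_i^{l/2-\beta}$ between $\rho$ and $\rho'$ for $i\le m$, and at $\rho$ for all $i$. Expand the sum to second order in $\delta$, with error $O(|\delta|^3)$. Then add the terms $i>m$ to each coefficient, at a cost $O(|\delta|^{\beta-1/2})$. This gives \eqref{eq:taylor} with constant term $\sum_i\tilde H_i'$. The same pairing at $\rho'=\rho$, with $m\to\infty$, shows that this term is $D$.
\end{proof}

\section{Corrections to Diffusion}
\subsection{The Dressed Density}
For $k\in[-\pi,\pi]$, let $\HH_k$ be the Hilbert space obtained by completing the complex local functions, modulo null vectors, under
\[
\langle g,g'\rangle_k:=\sum_xe^{ikx}\Cov(g^*,\tau_xg'),
\]
where $*$ denotes conjugation. In $\HH_k$, the shift $\tau_1$ acts as $e^{-ik}$, so $\dd$ acts as $d_k:=1-e^{-ik}$. By mixing, for $g\in\F_r$ and $g'\in\F_{r'}$,
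\begin{equation}\label{eq:cov}
\sum_x|x|^m|\Cov(g,\tau_xg')|\le C_m(r+r')^{m+1}\|g\|\|g'\|.
\end{equation}
In particular, $\|g\|_k\le Cr^{1/2}\|g\|$.

By Lemma \ref{lem:cut} iii), $P_tg$ defines an element of $\HH_k$ for local $g$, with norm continuous in $k$. For polynomials $p$ we have $\Var(p(\tau_1)g)=\frac1{2\pi}\int|p(e^{-ik})|^2\|g\|_k^2\,dk$, and $P_t$ commutes with shifts. It follows that $P_t$ is a self-adjoint contraction semigroup on each $\HH_k$, whose generator extends $L$. In particular, $\|P_tLg\|_k\le t^{-1}\|g\|_k$. The Fourier transform of $S$ is
\[
\hat S(k,t):=\sum_xe^{ikx}S(x,t)=\langle\eta_0,P_t\eta_0\rangle_k.
\]

By \eqref{eq:fdbound} and \eqref{eq:rem}, the series $\sum_if_i$, $\sum_iLf_i$ and $\sum_iH_i$ converge in every $\HH_k$, and \eqref{eq:fd} holds there. From now on, $f$ and $H$ denote the sums associated with $w=j$. Since $L\eta_0=\tau_{-1}\dd j=-d_k^*j$, the \textit{dressed density} $X:=\eta_0+d_k^*f$ satisfies
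\begin{equation}\label{eq:dress}
LX=-|d_k|^2H\quad\text{in }\HH_k.
\end{equation}

\subsection{Decay at a Fixed Wave Number}
For $t\ge1$ and $k\in[-\pi,\pi]$, define
\[
\ell:=\min\{\sqrt t,\pi/|k|\},\qquad \|g\|_*:=t\ell^{-5/2}\|P_tg\|_k,\qquad \varrho_n(x):=\max\{x^{n/2},x^{5/2}\}.
\]

\begin{proposition}\label{prop:decay}
Let $n\in\{0,1,2,3\}$, and let $g\in\F_r$ have degree at least $n$. Uniformly in $t$ and $k$:
\begin{enumerate}[i)]
\item $\|g\|_*\le C\varrho_n(r/\ell)\|g\|$;
\item if $n\in\{2,3\}$ and $r\le s\le\ell$, then
\[
\|g-\Pi_sg\|_*\le C(r/\ell)^{n/2}\big\{(s/\ell)^{1/2}+(n-2)|k|\ell\big\}\|g\|.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
\textit{Step 1: the case $n=0$.} If $\ell=\sqrt t$, the claim follows from $\|P_tg\|_k\le Cr^{1/2}\|g\|$. Let $\ell=\pi/|k|$, so that $|d_k|\ge2/\ell$. For a large constant $K$, it suffices to bound the finite quantity
\[
\Theta:=\sup\{tr^{-5/2}\|P_tg\|_k:\ r\ge K\ell,\ g\in\F_r,\ \|g\|\le1\}.
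\]
Take such a $g$, and put $g':=g-\tau_{\lfloor\ell\rfloor}g\in\F_{2r}$. As $|1-e^{-ik\lfloor\ell\rfloor}|\ge1$, we have $\|P_tg\|_k\le\|P_tg'\|_k$. Write $g'=\Pi_{Ar}g'+w$ with $A\ge2$. The mean of $g'$ vanishes at every density, so Lemma \ref{lem:ens} iii) with $n=6$ gives
\[
t\|P_t\Pi_{Ar}g'\|_k\le C\Theta(Ar)^{5/2}A^{-3}.
\]
Apply Theorem \ref{thm:fd} to $w$ at scale $Ar$. The terms $Lf_i$ contribute at most $\sum_i\|f_i\|_k\le C(Ar)^{5/2}$ to $t\|P_tw\|_k$. The terms $\dd H_i$ contribute at most
\[
\ell\sum_it\|P_t\dd^2H_i\|_k\le\ell\,\Theta\sum_i(M^iAr)^{5/2}\|\dd^2H_i\|\le C\ell\,\Theta(Ar)^{3/2}.
\]
Altogether, $\Theta\le CA^{5/2}+C\Theta(A^{-1/2}+A^{3/2}K^{-1})$. Choosing first $A$ and then $K$ large gives $\Theta\le C$. This also proves i) for every $n$ when $r\ge\ell$.

\textit{Step 2: the cases $n=1,2$.} Let $w\in\F_s$ satisfy $\Pi_sw=0$, with $s\le\ell$, and decompose it by Theorem \ref{thm:fd}. Then $\sum_i\|Lf_i\|_*\le C(s/\ell)^{5/2}\|w\|$ and $\|\dd H_i\|_*\le C\ell^{-1}\|H_i\|_*$. Suppose that i) holds with $n=m\in\{0,1\}$. It applies to the centred functions $H_i$, and since $\beta>5/2$ we obtain
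\begin{equation}\label{eq:w1}
\|w\|_*\le C(s/\ell)^{1+m/2}\|w\|.
\end{equation}
Now let $r\le s\le\ell$ and $s_l:=\min\{2^lr,s\}$. We write $g-\Pi_sg$ as the sum of $w^0:=g-\Pi_rg$ and the functions $w^l:=(\Pi_{s_{l-1}}-\Pi_{s_l})g$, stopping when $s_l=s$. By Lemma \ref{lem:ens} iii),
\begin{equation}\label{eq:dyadic}
w^l\in\F_{s_l},\qquad\Pi_{s_l}w^l=0,\qquad\|w^l\|\le C(r/s_l)^{n/2}\|g\|.
\end{equation}
For $n=m+1$, summing \eqref{eq:w1} over $l$ gives
\[
\|g-\Pi_sg\|_*\le C(r/\ell)^{n/2}(s/\ell)^{1/2}\|g\|.
\]
Also, $\|\Pi_\ell g\|_*\le C(r/\ell)^{n/2}\|g\|$ by Step 1 and Lemma \ref{lem:ens} iii). This proves i) first for $n=1$ and then for $n=2$, as well as ii) for $n=2$. In particular, $\|\bar\eta_0\|_*\le C\ell^{-1/2}$.

\textit{Step 3: the case $n=3$.} We must now keep track of the linear part of the $H_i$. Let $G\in\F_{r'}$ be centred, and let $\mathsf m$ be the average of $\bar\eta_x$ over $\Lambda_{r'}$. Then $G-\tilde G'\mathsf m$ has degree at least two, and its norm is at most $C\|G\|$ by Lemma \ref{lem:ens} i). Moreover, $\mathsf m=(1+O(|k|r'))\bar\eta_0$ in $\HH_k$. Step 2 therefore gives
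\[
\|G-\tilde G'\bar\eta_0\|_*\le C\varrho_2(r'/\ell)\|G\|.
\]
Applying this to each $H_i$ improves \eqref{eq:w1} to
\begin{equation}\label{eq:w2}
\|w-\mathfrak a(w)\,\dd\bar\eta_0\|_*\le C(s/\ell)^2\|w\|,\qquad\mathfrak a(w):=\sum_i\tilde H_i'.
\end{equation}
To identify $\mathfrak a(w)$, pair \eqref{eq:fd} with $X$ in $\HH_q$ and let $q\to0$. By \eqref{eq:dress}, the result is $\langle X,w\rangle_q=iq\chi\mathfrak a(w)+o(q)$. Expanding the left-hand side directly, with $\tilde w'=0$, gives
\[
\chi\mathfrak a(w)=\sum_xx\Cov(\eta_0,\tau_xw)+\langle f,w\rangle_0.
\]
The right-hand side defines a linear functional on all local functions. It is bounded by $Cr'^{3/2}\|G\|$ for $G\in\F_{r'}$, because $\sum_{|x|\le2r'}x\bar\eta_x$ has norm $O(r'^{3/2})$ and the remaining sites are controlled by mixing. If $g$ has degree at least three, we deduce that
\[
\Big|\sum_l\mathfrak a(w^l)\Big|=|\mathfrak a(g)-\mathfrak a(\Pi_sg)|\le Cr^{3/2}\|g\|.
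\]
Sum \eqref{eq:w2} over the pieces \eqref{eq:dyadic}, and use $\|\dd\bar\eta_0\|_*\le C|k|\ell^{-1/2}$. This proves ii). Taking $s=\ell$ then gives i), as in Step 2.
\end{proof}

\subsection{Asymptotics of the Memory Kernel}
From now on, $n=2$ in the setting of Theorem \ref{thm:main} i), and $n=3$ in the setting of item ii). Let $p_t(x):=(4\pi Dt)^{-1/2}e^{-x^2/(4Dt)}$ and
\[
W:=H-D\bar\eta_0,\qquad\lambda_t:=\min\{1,t^{-1/2}+|k|\}.
\]

\begin{proposition}\label{prop:kernel}
The following hold.
\begin{enumerate}[i)]
\item For all $t>0$ and $k\in[-\pi,\pi]$,
\[
\|P_tf\|_k\le C(1+k^2t)^{-4/5},\qquad\|P_tW\|_k\le C(1+k^2t)^{-1}\lambda_t^{(n-1)/2}.
\]
\item Let $t\to\infty$ and $k\sqrt t\to\kappa\in\mathbb R$, with $\kappa=0$ if $n=3$. Then
\[
t^{(n-1)/2}\langle W,P_tW\rangle_k\to\frac{\chi^n(D^{(n-1)})^2}{n!}\int e^{i\kappa x}p_1(x)^n\,dx.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
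For $t\le1$, item i) is trivial, so let $t\ge1$. Then $\ell^2/t$ is comparable to $(1+k^2t)^{-1}$, and $1/\ell$ to $\lambda_t$. Proposition \ref{prop:decay} with $n=1$, interpolated with the contraction bound when $r_i>\ell$, gives
\[
\|P_tf_i\|_k\le C(\ell^2/t)^{4/5}r_i^{21/10}\|f_i\|.
\]
This is summable, since $\|f_i\|\le Cr_i^{1-\beta}$.

Let $Q:=\bar h_0\bar h_{2b}$, which has degree two and satisfies $\tilde Q''=2$. By Theorem \ref{thm:fd} ii), $W=\sum_iW^i$, where
\[
W^i:=H_i-\tilde H_i'\bar\eta_0-\tfrac12(n-2)\tilde H_i''Q
\]
has degree at least $n$, and the $n$-th density derivatives of the $W^i$ add up to $D^{(n-1)}$. We claim that
\begin{equation}\label{eq:Wi}
\ell^{n/2}\|W^i\|_*\le Cr_i^{5/2}\|H_i\|\le Cr_i^{5/2-\beta}.
\end{equation}
For $r_i\le\ell$, apply Proposition \ref{prop:decay} to $W^i$, whose norm is at most $Cr_i\|H_i\|$. For $r_i>\ell$, apply it to the three terms separately and use Lemma \ref{lem:ens} i). Summing over $i$ completes the proof of i).

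We turn to ii). We have $\langle W,P_tW\rangle_k=\|P_{t/2}W\|_k^2$, so we use $\ell$ and $\|\cdot\|_*$ at time $t/2$. Here $\ell$ is of order $R:=\sqrt t$. By \eqref{eq:Wi}, it suffices to treat a local function $g$ with $\tilde g(\rho')=\alpha(\rho'-\rho)^n+O(|\rho'-\rho|^{n+1})$, and to obtain the limit $\alpha^2n!\chi^n\int e^{i\kappa x}p_1^n$.

For $m\ge2b$, define the product of averages
\[
B_m:=\prod_{l=1}^n\Big(\frac1m\sum_{x=2lm+1}^{(2l+1)m}\bar h_x\Big).
\]
It satisfies $\|B_m\|\le Cm^{-n/2}$, and has degree $n$ by Lemma \ref{lem:h} iii). Take $m=\lfloor\delta R\rfloor$ with $\delta$ small, and $s=10m$. The same lemma gives $\Pi_sB_m=\Pi_sB_{2b}$, so that
\[
g-\alpha B_m=(g-\Pi_sg)-\alpha(B_m-\Pi_sB_m)+\Pi_s(g-\alpha B_{2b}).
\]
The first two terms are bounded by Proposition \ref{prop:decay} ii). The third has $\|\cdot\|_*$-norm $O(s^{-(n+1)/2})$, because $g-\alpha B_{2b}$ has degree at least $n+1$. Since $(n-2)|k|\ell\to0$, we obtain
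\begin{equation}\label{eq:replace}
\limsup_{t\to\infty}\ell^{n/2}\|g-\alpha B_m\|_*\le C\delta^{1/2}.
\end{equation}

It remains to compute the correlations of $G:=R^{n/2}B_m$. This sequence converges weakly to $G^\infty:=\chi^{n/2}\prod_l\xi(\iota_l)$, where $\iota_l:=\delta^{-1}\mathbf 1_{[2l\delta,(2l+1)\delta]}$. For $z>0$, let $u:=(z-R^2L)^{-1}G$. Then $\|u\|^2+R^2\Dir(u)$ is bounded. Test the resolvent equation against the functions of Lemma \ref{lem:hom}, and use \eqref{eq:gen}. This shows that every weak limit point $U$ satisfies
\[
(z-D\Delta)U_l=G^\infty_l\quad\text{on }\mathbb R^l,\ \text{for all }l,
\]
which determines $U$. By Lemma \ref{lem:compact}, $E[u\,\tau_xG]$ converges when $x/R$ does, and the limit is given by the resolvent of $D\Delta$.

The spectral measures of $-R^2L$ for the pairs $(G,\tau_xG)$ have bounded total variation. The functions $\lambda\mapsto(z+\lambda)^{-1}$ span a dense subspace of $C_0([0,\infty))$. Hence the semigroups converge too: if $x/R\to x'$, then
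\[
E[G\,P_t\tau_xG]\to\chi^n\sum_{\pi\in\mathfrak S_n}\prod_l\big\langle\iota_l,(p_1*\iota_{\pi(l)})(\cdot-x')\big\rangle.
\]
By Lemma \ref{lem:cut} iii) and mixing, the left-hand side is bounded by $C_\delta e^{-c|x|/R}$. We may thus pass to the limit in
\[
R^{n-1}\langle B_m,P_tB_m\rangle_k=R^{-1}\sum_xe^{ikx}E[G\,P_t\tau_xG].
\]
As $\delta\to0$, the result tends to $n!\chi^n\int e^{i\kappa x}p_1^n$. Together with \eqref{eq:replace}, this proves ii).
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
\begin{proof}
\textit{Step 1: an exact formula.} Let $a:=D|d_k|^2$, so that $a\ge ck^2$ and $a=Dk^2+O(k^4)$. Put $W_k:=W-Dd_k^*f$. By \eqref{eq:dress}, $(L+a)X=-|d_k|^2W_k$. Consequently,
\begin{align*}
\frac{d^2}{dt^2}\big(e^{at}\langle X,P_tX\rangle_k\big)&=|d_k|^4e^{at}\langle W_k,P_tW_k\rangle_k,\\
P_tX&=e^{-at}X-|d_k|^2\int_0^te^{-a(t-s)}P_sW_k\,ds.
\end{align*}
Integrating the first identity twice and substituting $\eta_0=X-d_k^*f$, we find
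\begin{align}
\hat S(k,t)={}&e^{-at}\big(\|\eta_0\|_k^2-|d_k|^2\|f\|_k^2-t|d_k|^2\langle X,W_k\rangle_k\big)+|d_k|^2\langle f,P_tf\rangle_k\label{eq:l1}\\
&+2|d_k|^2\operatorname{Re}\Big(d_k^*\int_0^te^{-a(t-s)}\langle W_k,P_sf\rangle_k\,ds\Big)+\mathcal M(k,t),\label{eq:l2}
\end{align}
where the memory term is
\[
\mathcal M(k,t):=|d_k|^4\int_0^t(t-s)e^{-a(t-s)}\langle W_k,P_sW_k\rangle_k\,ds.
\]

\textit{Step 2: uniform bounds.} Let $t\ge2$ and $\kappa:=k\sqrt t$. The function $\|\eta_0\|_k^2$ is smooth and even, so it equals $\chi+O(k^2)$. By \eqref{eq:cov} and $\beta>3$, the function $\langle\eta_0,W\rangle_k$ is $C^2$ in $k$, while $\langle f,W\rangle_k$ and $\langle\eta_0,f\rangle_k$ are $C^1$. The first vanishes at $k=0$, by Theorem \ref{thm:fd} ii). Since $f$ and $W$ are real, it follows that $\langle X,W_k\rangle_k$ is a purely imaginary multiple of $k$ up to $O(k^2)$. But it is real by self-adjointness, so it is $O(k^2)$. With Proposition \ref{prop:kernel} i), the right-hand side of line \eqref{eq:l1} therefore equals
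\[
\chi e^{-D\kappa^2}+O\big(t^{-1}(1+|\kappa|)^{-6/5}\big).
\]

The same proposition gives $\|P_sW_k\|_k\le C(1+k^2s)^{-4/5}\lambda_s^{(n-1)/2}$. We split the two time integrals at $t/2$. For $s\le t/2$, we use $e^{-a(t-s)}\le e^{-c\kappa^2}$ and
\[
\int_0^t\lambda_s^p\,ds\le C(1+|\kappa|)^2\times\begin{cases}t^{1-p/2}&p\in\{\frac12,1\},\\ \log t&p=2.\end{cases}
\]
For $s\ge t/2$, we use $\lambda_s\le Ct^{-1/2}(1+|\kappa|)$, and the fact that $k^2e^{-a(t-s)}$ and $k^4(t-s)e^{-a(t-s)}$ have bounded integrals in $s$. Set $\varepsilon_t:=t^{-1/2}$ if $n=2$, and $\varepsilon_t:=t^{-1}\log t$ if $n=3$. We obtain
\begin{equation}\label{eq:dom}
\begin{split}
|\hat S(k,t)-\chi e^{-D\kappa^2}-\mathcal M(k,t)|&\le Ct^{-(n+1)/4}(1+|\kappa|)^{-6/5},\\
|\mathcal M(k,t)|&\le C\varepsilon_t(1+|\kappa|)^{-6/5}.
\end{split}
\end{equation}
In both cases, $t^{-(n+1)/4}=o(\varepsilon_t)$.

\textit{Step 3: the limit of the memory term.} Fix $\kappa$, and note that $\|P_s(W_k-W)\|_k\le C|k|$. For $n=2$, Proposition \ref{prop:kernel} and dominated convergence give
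\begin{equation}\label{eq:lim2}
\frac{\mathcal M}{\varepsilon_t}\to\frac{\chi^2(D')^2}2\,\kappa^4\int_0^1(1-\sigma)e^{-D\kappa^2(1-\sigma)}\,\frac{e^{-D\kappa^2\sigma/2}}{\sqrt{8\pi D\sigma}}\,d\sigma.
\end{equation}
For $n=3$, the same proposition shows that, uniformly in $s\in[\log t,t/\log t]$,
\[
s\langle W_k,P_sW_k\rangle_k\to\frac{\chi^3(D'')^2}6\int p_1^3=\frac{\chi^3(D'')^2}{24\sqrt3\,\pi D}.
\]
The remaining times contribute $O(\log\log t)$ to $\int_0^t\langle W_k,P_sW_k\rangle_k\,ds$. Hence
\begin{equation}\label{eq:lim3}
\frac{\mathcal M}{\varepsilon_t}\to\frac{\chi^3(D'')^2}{24\sqrt3\,\pi D}\,\kappa^4e^{-D\kappa^2}.
\end{equation}

\textit{Step 4: Fourier inversion.} Extend $\hat S$ by zero outside $[-\pi,\pi]$. By \eqref{eq:dom}, the function $\varepsilon_t^{-1}(\hat S-\chi e^{-D\kappa^2})$ converges in $L^1(d\kappa)$ to the limit in \eqref{eq:lim2} or \eqref{eq:lim3}. So the inverse Fourier transforms converge uniformly in $x$. Since
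\[
\partial_x^4p_t(x)=\frac{y^4-12y^2+12}{16D^2t^2}\,p_t(x),
\]
the limit \eqref{eq:lim3} gives item ii).

For item i), \eqref{eq:lim2} shows that $t(S(x,t)-\chi p_t(x))$ equals, up to a uniform $o(1)$,
\[
\frac{\chi^2(D')^2}{2\sqrt{8\pi D}}\int_0^1\frac{1-\sigma}{\sqrt\sigma}\,(\partial_x^4p_{1-\sigma/2})(x/\sqrt t)\,d\sigma.
\]
With $\sigma=2v^2/(1+v^2)$ and $q:=1+v^2$, this becomes
\[
\frac{\chi^2(D')^2}{\sqrt{4\pi}\,D^3}\cdot\frac{e^{-y^2/4}}{32\sqrt\pi}\int_0^1(1-v^2)(q^2y^4-12qy^2+12)\,e^{-v^2y^2/4}\,dv.
\]
The integrand equals
\[
\frac d{dv}\Big[\big(2y^2v^5+(2y^2-4)v^3+(12-2y^2)v\big)e^{-v^2y^2/4}\Big]+y^2(y^2-10)e^{-v^2y^2/4}.
\]
The integral is thus $(2y^2+8)e^{-y^2/4}+\sqrt\pi\,y(y^2-10)\erf(y/2)$, and the whole expression is $\chi^2(D')^2\mathsf F_1(y)/(\sqrt{4\pi}D^3)$. This is item i).
\end{proof}

\appendix
\section{On the Invariant Measure}\label{app}
\subsection{A Gradient Current}
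\begin{proof}[Proof of Lemma \ref{lem:h}]
Let $\eta^{\hat x}$ be obtained from $\eta$ by deleting the site $x$ and closing the gap. Computed on a large ring, the difference $\mathscr U(\eta)-\mathscr U(\eta^{\hat x})$ involves only the sites within distance $b-1$ of $x$. For a constant $C_0>0$, define
\[
h_x(\eta):=C_0\,\eta_x\exp\{\mathscr U(\eta)-\mathscr U(\eta^{\hat x})\},\qquad c_0^\circ:=h_0+h_1.
\]
If $\eta_0=\eta_1$, then $h_0=h_1$. It follows that $h_0-h_1=c_0^\circ\ee$ in all cases. If $\eta_0=1$ and $\eta_1=0$, deleting $0$ from $\eta$ and deleting $1$ from $\eta^{0,1}$ give the same configuration. So $c_0^\circ e^{-\mathscr U}$ is invariant under the exchange, which proves i).

Apply \eqref{eq:ibp} to $g=\sum_{|x|\le s}x\eta_x$ and let $s\to\infty$. This gives $\chi\tilde h'=\frac12E[j^\circ\ee]>0$, and we choose $C_0$ so that ii) holds.

For iii), move one factor from $x$ to $x+1$. The product changes by $\tau_xj^\circ$ times a function which does not depend on $\eta_x$ or $\eta_{x+1}$. By \eqref{eq:ibp}, this term has mean zero at every density, and it is annihilated by $\Pi_s$. Any two admissible tuples are connected by such moves. Sending the points far apart identifies the mean.
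\end{proof}

\subsection{Moving a Particle}
\begin{proof}[Proof of Lemma \ref{lem:flip}]
Let $x\in\Lambda_r$ and $y:=r+1$. On the event $\{\eta_x\ne\eta_y\}$ we have $|f(\eta^{x,y})-f(\eta)|=|\partial_xf|$, and this event has probability at least $c$ given $\F_r$. Realise the exchange by moving the value at $x$ to $y$, and then the former value at $y$ back to $x$. This uses each bond at most twice.

Every intermediate configuration is obtained from $\eta$ by cutting it at a bounded number of places and shifting the pieces. Since $\mathscr U$ is translation invariant and of finite range, its energy differs from that of $\eta$ by $O(1)$. The Cauchy-Schwarz inequality and a change of variables give $\|\partial_xf\|^2\le Cr\Dir(f)$. The second claim follows from \eqref{eq:lsi}.
\end{proof}

\subsection{Equivalence of Ensembles via the Transfer Matrix}
\begin{proof}[Proof of Lemma \ref{lem:ens}]
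Let $T_z$ be the transfer matrix on words of length $b-1$ at chemical potential $\vartheta+z$, normalised so that $T_0$ has spectral radius one. For complex $|z|\le2z_0$, with $z_0$ small, it has a simple leading eigenvalue $e^{\Psi(z)}$ with a uniform gap. The function $\Psi$ is analytic, with $\Psi(0)=0$, $\Psi'(0)=\rho$ and $\Psi''(0)=\chi$.

On $\F_r$, the density of the tilted measure is
\[
Z_z=A_z\exp\Big\{z\sum_{x\in\Lambda_r}\eta_x-|\Lambda_r|\Psi(z)\Big\},
\]
where $A_z$ depends only on the two boundary words. It is analytic and bounded, and it is bounded below for real $z$. This proves ii). For $|z|\le z_0$, the function $\hat g(z):=E[gZ_z]$ satisfies
\[
|\hat g(z)|\le C\|g\|\exp\big\{\tfrac12|\Lambda_r|\big(\Psi(2\operatorname{Re}z)-2\operatorname{Re}\Psi(z)\big)\big\}\le Ce^{Cr|z|^2}\|g\|.
\]
Cauchy's estimates on a disc of radius $z_0r^{-1/2}$ prove i). If $g$ has degree at least $n$, the Schwarz lemma on the same disc gives
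\begin{equation}\label{eq:schwarz}
|\hat g(z)|\le C(r|z|^2)^{n/2}e^{Cr|z|^2}\|g\|,\qquad|z|\le z_0.
\end{equation}

For iii), we may assume that $s\ge Kr$ with $K$ large. Let $N$ be the number of particles in $I:=I_s$, and $\zeta$ the boundary condition. Replacing the powers of $T_z$ on both sides of $\Lambda_r$ by their leading parts gives, for $|z|\le z_0$,
\[
E[ge^{zN}\mid\zeta]=\hat g(z)E[e^{zN}\mid\zeta]+O\big(e^{|I|\operatorname{Re}\Psi(z)-cs}\|g\|\big).
\]
Let $|m/|I|-\rho|\le\delta_0$ with $\delta_0$ small, and choose $z_m\in\mathbb R$ with $\Psi'(z_m)=m/|I|$. We compute $E[g;N=m\mid\zeta]$ by Fourier inversion on the segment $z=z_m+iv$, $|v|\le\pi$.

For $|v|\le z_0/2$, we use \eqref{eq:schwarz} and $|E[e^{zN}\mid\zeta]|\le Ce^{|I|\Psi(z_m)-csv^2}$. For the other $v$, the spectral radius of $T_z$ is strictly smaller than that of $T_{z_m}$, because the empty and the full word carry loops with phases $1$ and $e^{iv}$. Hence $E[ge^{zN}\mid\zeta]=O(e^{|I|\Psi(z_m)-cs}\|g\|)$ there. The local central limit theorem for the tilted chain gives $\mu(N=m\mid\zeta)\ge cs^{-1/2}e^{|I|\Psi(z_m)-mz_m}$. Altogether,
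\[
|E[g\mid N=m,\zeta]|\le C\big\{(rz_m^2+r/s)^{n/2}e^{Crz_m^2}+e^{-cs}\big\}\|g\|.
\]
On the event $\{|N/|I|-\rho|\le\delta_0\}$, the variable $\sqrt s\,z_N$ has Gaussian tails, uniformly in $s$. For large $K$, this event therefore contributes at most $C(r/s)^n\|g\|^2$ to $\|\Pi_sg\|^2$. Its complement has probability at most $Ce^{-cs}$ given $\F_r$, so by Jensen's inequality it contributes at most $Ce^{-cs}\|g\|^2$.
\end{proof}

\begin{thebibliography}{JLQY99}
\bibitem[AL87]{al87} M.~Avellaneda and F.-H.~Lin. Compactness methods in the theory of homogenization. \textit{Comm. Pure Appl. Math.} 40 (1987), 803--847.
\bibitem[CCR05]{ccr05} N.~Cancrini, F.~Cesi and C.~Roberto. Diffusive long-time behavior of Kawasaki dynamics. \textit{Electron. J. Probab.} 10 (2005), 216--249.
\bibitem[CM00]{cm00} N.~Cancrini and F.~Martinelli. On the spectral gap of Kawasaki dynamics under a mixing condition revisited. \textit{J. Math. Phys.} 41 (2000), 1391--1423.
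\bibitem[CDH19]{cdh19} X.~Chen-Lin, L.~V.~Delacr\'etaz and S.~A.~Hartnoll. Theory of diffusive fluctuations. \textit{Phys. Rev. Lett.} 122 (2019), 091602.
\bibitem[Del26]{del26} L.~V.~Delacr\'etaz. Boulder lectures on thermal dynamics and hydrodynamic EFTs. arXiv:2606.02391.
\bibitem[FGW24]{fgw24} T.~Funaki, C.~Gu and H.~Wang. Quantitative homogenization and hydrodynamic limit of non-gradient exclusion process. arXiv preprint, 2024.
\bibitem[GGM22]{ggm22} A.~Giunti, C.~Gu and J.-C.~Mourrat. Quantitative homogenization of interacting particle systems. \textit{Ann. Probab.} 50 (2022), 1885--1946.
\bibitem[GJ14]{gj14} P.~Gon\c calves and M.~Jara. Nonlinear fluctuations of weakly asymmetric interacting particle systems. \textit{Arch. Ration. Mech. Anal.} 212 (2014), 597--644.
\bibitem[GJS17]{gjs17} P.~Gon\c calves, M.~Jara and M.~Simon. Second order Boltzmann-Gibbs principle for polynomial functions and applications. \textit{J. Stat. Phys.} 166 (2017), 90--113.
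\bibitem[GRS25]{grs25} P.~Gon\c calves, M.~C.~Ricciuti and G.~M.~Sch\"utz. Stochastic Burgers equation from non-product stationary measures via a generalised second-order Boltzmann-Gibbs principle. arXiv preprint, October 2025.
\bibitem[GMN24]{gmn24} C.~Gu, J.-C.~Mourrat and M.~Nitzschner. Quantitative equilibrium fluctuations for interacting particle systems. arXiv:2401.10080.
\bibitem[GY25]{gy25} C.~Gu and L.~Yang. Relaxation to equilibrium of conservative dynamics II: non-gradient exclusion processes. arXiv:2509.20797.
\bibitem[GYZ26]{gyz26} C.~Gu, L.~Yang and L.~Zhao. Scaling limit of additive functionals for reversible non-gradient exclusion process: critical cases. arXiv:2606.13442.
\bibitem[GZ26]{gz26} C.~Gu and B.~Zhou. Quadratic fluctuations of speed-change Kawasaki dynamics. arXiv:2607.01629.
\bibitem[JLQY99]{jlqy99} E.~Janvresse, C.~Landim, J.~Quastel and H.-T.~Yau. Relaxation to equilibrium of conservative dynamics I: zero-range processes. \textit{Ann. Probab.} 27 (1999), 325--360.
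\bibitem[LY93]{ly93} S.~L.~Lu and H.-T.~Yau. Spectral gap and logarithmic Sobolev inequality for Kawasaki and Glauber dynamics. \textit{Comm. Math. Phys.} 156 (1993), 399--433.
\bibitem[MAD24]{mad24} A.~A.~Michailidis, D.~A.~Abanin and L.~V.~Delacr\'etaz. Corrections to diffusion in interacting quantum systems. \textit{Phys. Rev. X} 14 (2024); arXiv:2310.10564.
\bibitem[Nag98]{nag98} Y.~Nagahata. The gradient condition for one-dimensional symmetric exclusion processes. \textit{J. Stat. Phys.} 91 (1998), 587--602.
\bibitem[Spo91]{spo91} H.~Spohn. \textit{Large Scale Dynamics of Interacting Particles}. Springer, 1991.
\bibitem[VY97]{vy97} S.~R.~S.~Varadhan and H.-T.~Yau. Diffusive limit of lattice gas with mixing conditions. \textit{Asian J. Math.} 1 (1997), 623--678.
\bibitem[Zeg90]{zeg90} B.~Zegarlinski. Log-Sobolev inequalities for infinite one dimensional lattice systems. \textit{Comm. Math. Phys.} 133 (1990), 147--162.
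\end{thebibliography}

\end{document}
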